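# Global Strichartz estimates for the hydrogen atom and for attractive long-range potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global-in-time Strichartz estimates on the continuous subspace of $-\Delta-Z|x|^{-\mu}$, for all $Z>0$, $0<\mu<2$ and $d\ge2$. They hold for every admissible pair, including the endpoint. The result allows large, singular, non-radial perturbations and needs no spectral assumption. It covers the hydrogen atom and all one-electron molecules. We also treat the bound states near the ionization threshold, show that the double-endpoint inhomogeneous estimate always fails, and show that the decay exponent required of the perturbation cannot be lowered.

## 1. Introduction

### 1.1 The problem and previous results

Looi and Sussman [LS] describe Schrödinger waves in all large-time, large-radius regimes, for potentials of size $O(|x|^{-3})$ with no zero-energy resonance or eigenvalue. They set aside Coulomb-like potentials. For attractive potentials of that kind, a more basic global question has been open in dimensions $d\geq 2$: do the scattering states satisfy the space-time bounds of free waves? We answer this question.

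Call $(p,q)$ *admissible* if $2\le p\le\infty$, $2\le q<\infty$ and $2/p+d/q=d/2$. The free Strichartz estimates say that $e^{it\Delta}:L^2\to L^p(\mathbb R;L^q(\mathbb R^d))$ is bounded for all such pairs [KT]. Under spectral assumptions they extend to potentials with at least inverse-square decay [RoS, BPST, HZ]. For decay like $|x|^{-\mu}$ with $\mu<2$, they can fail [GVV]. The best previous positive results in this range are as follows.

* **Repulsive potentials.** Mizutani [Mi] proved global Strichartz estimates; see also Taira [Ta]. Black, Toprak, Vergara and Zou [BTVZ] proved $t^{-3/2}$ decay for radial data in the Coulomb case.
* **Attractive potentials, weighted $L^2$ theory.** There are infinitely many eigenvalues, accumulating at $0$. The low-energy resolvent is analysed in [Yaf, FS, DS, Su, IT]. The optimal local decay rate is only $t^{-1}$ [Yaf, FS].
* **Attractive potentials, $d=1$.** Hoshiya and Taira [HT] proved dispersive and Strichartz estimates. They note that the free dispersive estimate fails for $d\ge3$, and leave open whether Strichartz estimates hold in higher dimensions even for some pairs.
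* **The exact hydrogen atom.** Gao, Jia and Zhang [GJZ] proved the sharp $L^1\to L^\infty$ bound $C(|t|^{-3/2}+|t|^{-1})$ in $d=3$. This decay is too slow for the usual $TT^*$ argument to give any admissible pair with $q>2$.

### 1.2 Results

Let $d\ge2$ and $0<\mu<2$. Let $H=-\Delta+V$ be defined as a form sum, where $V(x)=-U(|x|)+W(x)$ is real and satisfies:

**(A1)** $U\in C^\infty([0,\infty))$, and for some $c>0$,
$$U\ge c\langle r\rangle^{-\mu},\qquad |U^{(m)}|\le C_m\langle r\rangle^{-\mu-m}\quad(m\geq0),\qquad 2U+rU'\ge cU.$$

**(A2)** $W\in L^\sigma_{\rm loc}(\mathbb R^d)$ for some $\sigma>d/2$, and $|W(x)|\le C|x|^{-\beta}$ for $|x|\ge r_0$, with $\beta>1+\mu/2$.

Taking $U=Z\langle r\rangle^{-\mu}$ shows that the class contains $V=-\sum_{j=1}^n Z_j|x-x_j|^{-\mu}$ whenever $Z=\sum Z_j>0$.

Put $P_c=1_{[0,\infty)}(H)$. The negative spectrum is discrete, and (6.1) below shows that $P_c$ is the projection onto the absolutely continuous subspace.

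**Theorem 1.** *Assume (A1) and (A2). For every admissible pair,*
$$\|e^{-itH}P_cf\|_{L^p(\mathbb R;L^q)}\le C\|f\|_{2}.\tag{1.1}$$
*If $(\tilde p,\tilde q)$ is also admissible and $(p,\tilde p)\ne(2,2)$, then*
$$\Big\|\int_0^te^{-i(t-s)H}P_cF(s)\,ds\Big\|_{L^p(\mathbb R;L^q)}\le C\|F\|_{L^{\tilde p'}(\mathbb R;L^{\tilde q'})}.\tag{1.2}$$

We deduce this from an estimate that is uniform across the threshold.

**Theorem 2.** *Assume (A1) and (A2), and let $(p,q)$ be admissible. For all $\varepsilon\ge0$ and all bounded intervals $J$,*
$$\|e^{-itH}1_{[-\varepsilon,\infty)}(H)f\|_{L^p(J;L^q)}\le C\big(1+|J|\,\varepsilon^{\frac12+\frac1\mu}\big)^{1/p}\|f\|_2 .\tag{1.3}$$

For hydrogen, $\varepsilon^{-3/2}$ is comparable to the Kepler period at energy $-\varepsilon$. The growth factor is then optimal at $(p,q)=(2,6)$: the $n$-th normalized radial eigenfunction has $\varepsilon\asymp n^{-2}$ and size $n^{-3/2}$ on a fixed ball.

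**Theorem 3.**

(a) *Let $d\ge3$. For every $H$ satisfying (A1) and (A2), estimate (1.2) fails when $p=\tilde p=2$.*

(b) *Let $U$ satisfy (A1) and let $\beta<1+\mu/2$. There is a smooth real $W=O(\langle x\rangle^{-\beta})$ such that (1.1) fails on the continuous subspace of $H$ for every admissible pair with $q>2$.*

These are estimates for arbitrary $L^2$ data. We do not derive asymptotic expansions, and we do not treat the borderline $\beta=1+\mu/2$.

### 1.3 Method

Local smoothing and a short-time parametrix give a uniform Strichartz bound on each dyadic annulus, as in Staffilani–Tataru [ST]. The difficulty is to sum over annuli. A particle of energy $E$ is far from free until $|x|\sim E^{-1/\mu}$, so the number of non-perturbative annuli is unbounded as $E\to0$.

We treat the radius as the evolution variable. A monotonicity formula sums the part of the wave that has large angular momentum (§3). The rest is a superposition of incoming and outgoing WKB waves. As in [BT, HZ], we estimate these two families separately, which avoids conjugate points.

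The main new step is that WKB waves on different annuli are almost orthogonal in the Strichartz norm (§4). To prove this, we continue them to slightly negative energies, by an amount depending on the annulus. This removes the sharp cutoff at $E=0$ that causes the $t^{-1}$ decay.

## 2. Notation and local estimates

We may assume $r_0\ge1$, $\sigma<\infty$ and $\beta=1+\mu/2+2\gamma\le2$ with $\gamma>0$. In (1.3), pairs with $p>q$ follow by Hölder's inequality from the pair with $p=q$ and the pair $(\infty,2)$. So in §§2–5 we fix an admissible pair with $2\le p\le q<\infty$. Write
$$X(\Omega)=L^p(\mathbb R;L^q(\Omega)),\quad X=X(\mathbb R^d),\quad B_r=\{|x|<r\},\quad A_\rho=\{\rho\le|x|<2\rho\}.$$
Fix an even $\chi\in C_c^\infty((-2,2))$ that equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. We use $\hat u(E)=(2\pi)^{-1/2}\int e^{itE}u(t)\,dt$.

Let $\nu_0=(d-2)/2$ and $\nu=(-\Delta_{S^{d-1}}+\nu_0^2)^{1/2}$. On spherical harmonics of degree $\ell$, the operator $\nu$ acts as the number $\ell+\nu_0$. Set
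$$P=\partial_r^2+E+U(r)-\nu^2/r^2 .$$
If $v=r^{(d-1)/2}\phi$, then
$$Pv=\big(W-\tfrac1{4r^2}\big)v-r^{(d-1)/2}(H-E)\phi.\tag{2.1}$$
Let $\mathcal H=L^2(\mathbb R_E\times S^{d-1})$. For an $\mathcal H$-valued function $v(r)$, put
$$\mathcal Fv(t,r\omega)=(2\pi)^{-1/2}r^{-(d-1)/2}\int e^{-itE}v(r,E,\omega)\,dE .$$

We use four standard facts.

**(S1) Short times** [Yaj, KT]. We have $\|e^{-itH}f\|_{L^p([0,1];L^q)}\lesssim\|f\|_2$, and $\|e^{-itH}-e^{it\Delta}\|_{L^2\to L^2}\to0$ as $t\to0$. Both follow from Duhamel's formula and the free estimates, since $V\in L^\sigma+L^\infty$. Indeed, for the admissible pair with $q_0=2\sigma'$, the $L^\sigma$ part of $V$ maps $L^{p_0}([0,t];L^{q_0})$ to its dual with norm $O(t^{1-d/(2\sigma)})$.

**(S2) Fujiwara's theorem** [Fu]. Suppose $\tilde V$ is real and smooth, and its derivatives of order $j$ are bounded by $M_j$ for each $j\ge2$. Then $\|e^{-it(-\Delta+\tilde V)}\|_{L^1\to L^\infty}\le C|t|^{-d/2}$ for $|t|\le t_0$, where $C,t_0$ depend only on $d$ and the $M_j$.

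Apply this to
$$H_\rho=-\Delta-(1-\chi(8|x|/\rho))U(|x|),\qquad\rho\ge1,$$
after rescaling time by $T_0=\rho^{1+\mu/2}$ and space by $T_0^{1/2}$. For $j\geq2$, the $j$-th derivatives of the rescaled potential are $O((T_0^{1/2}/\rho)^{j-2})=O(1)$. By [KT], $e^{-itH_\rho}$ satisfies the Strichartz estimates on intervals of length $O(\rho^{1+\mu/2})$, uniformly in $\rho$.

**(S3) Caccioppoli's inequality.** Let $\Omega\Subset\Omega'$ be dilates by $\rho$ of two fixed annuli, with $\Omega'\subset\{|x|\ge r_0\}$. If $\kappa^2\gtrsim E_++\rho^{-\mu}$, then
$$\|\nabla\phi\|_{L^2(\Omega)}\lesssim\kappa\|\phi\|_{L^2(\Omega')}+\kappa^{-1}\|(H-E)\phi\|_{L^2(\Omega')} .$$
The same holds for two fixed balls, with $\rho=1$. To see this, pair the equation with $\zeta^2\phi$ for a cutoff $\zeta$; on balls, use that $V$ is infinitesimally form bounded. The inequality also holds for $-\Delta$ and $-\Delta-U$, without reference to $r_0$.

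**(S4) Unique continuation** ([JK]; [ABG] for $d=2$). An $H^1_{\rm loc}$ solution of $(-\Delta+V-E)\phi=0$ that vanishes on an open set vanishes identically.

**Lemma 2.1.** *Let $\tilde H$ be self-adjoint, with $\|e^{-it\tilde H}f\|_{L^p([0,T];L^q)}\lesssim\|f\|_2$. Then*
$$\|u\|_X^2\lesssim T^{-1}\|u\|_{L^2L^2}^2+T\|(i\partial_t-\tilde H)u\|^2_{L^2L^2}.$$

*Proof.* Use a smooth partition of unity in time, subordinate to intervals of length $T$. Apply Duhamel's formula and the Minkowski and Cauchy–Schwarz inequalities to each piece. Then sum, using $\ell^2\subset\ell^p$. ∎

**Lemma 2.2.** *Let $\rho\ge2$, $\kappa\gtrsim\rho^{-\mu/2}$ and $T=\rho/\kappa$. If $v$ is supported in $|E|\le2\kappa^2$, then*
$$\|\mathcal Fv\|^2_{X(A_\rho)}\lesssim\int_{\rho/2}^{4\rho}\big(T^{-1}\|v\|_{\mathcal H}^2+T\|Pv\|_{\mathcal H}^2\big)\,dr .$$

*Proof.* Note that $T\lesssim\rho^{1+\mu/2}$ and $\rho\kappa\gtrsim1$. Let $\zeta\in C_c^\infty((1/2,4))$ equal $1$ on $[1,2]$, and apply Lemma 2.1 with $\tilde H=H_\rho$ to $\zeta(|x|/\rho)\mathcal Fv$. On the support of the cutoff,
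$$(i\partial_t-H_\rho)\mathcal Fv=\mathcal F\big(Pv+v/(4r^2)\big),$$
and $r^{-2}\lesssim T^{-1}$. By (S3), the commutator with the cutoff has norm $\lesssim T^{-1}\|v\|+(\rho\kappa)^{-1}\|Pv\|$, with norms in $L^2([\rho/2,4\rho];\mathcal H)$. ∎

## 3. A uniform estimate for quasimodes

Define the local momentum and the crossing time by
$$k(r,E)=(E+U(r))^{1/2},\qquad \tau(r,E)=r\,(E_++r^{-\mu})^{-1/2}.$$
Note that $\tau(r,E)/r$ is increasing in $r$. By (A1) we can fix $c_0\in(0,1)$ so that, whenever $R\ge1$, $E\ge-c_0R^{-\mu}$ and $1\le r\le4R$,
$$k\asymp(E_++r^{-\mu})^{1/2},\qquad|\partial_r^mk|\lesssim r^{-m}k,\qquad\partial_r(rk)\asymp k .\tag{3.1}$$
If also $r\ge r_0$, then
$$|W|+r^{-2}\lesssim r^{-1-2\gamma}k.\tag{3.2}$$

For $\phi\in D(H)$ put $v=r^{(d-1)/2}\phi$, $w=k^{1/2}v$, $M=\nu/(rk)$, and
$$Q_{R,E}(\phi)^2=\tau(R,E)^{-1}\|\phi\|^2_{L^2(B_{4R})}+\tau(R,E)\|(H-E)\phi\|^2_{L^2(B_{4R})}.$$

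**Proposition 3.1.** *There is $r_1\geq 2r_0$ such that, uniformly for $R\ge1$, $E\ge-c_0R^{-\mu}$ and $\phi\in D(H)$,*
$$\|\phi\|_{L^2(B_r)}^2\lesssim\tau(r,E)\,Q_{R,E}(\phi)^2\qquad(1\le r\le4R),\tag{3.3}$$
$$\int_{2r_1}^{2R}\|Mw\|^2_{L^2(S^{d-1})}\frac{dr}r\lesssim Q_{R,E}(\phi)^2\qquad(R\ge2r_1).\tag{3.4}$$

The proof uses Kato's spherical energy method [Ka], with a weight like that in [Da]. Related threshold estimates are in [FS, IT]. We give a full proof because we need negative energies and singular potentials.

*Proof.* For bounded $R$, (3.3) is immediate, so we assume $R\ge2r_1$, with $r_1$ chosen below. Write $Q=Q_{R,E}(\phi)$ and $F=(H-E)\phi$. Unlabelled norms are in $L^2(S^{d-1})$, and a dot denotes $k^{-1}\partial_r$. The computations are justified because $\phi\in H^2_{\rm loc}(|x|>r_0)$.

**Step 1: monotonicity.** A direct computation gives
$$g:=k\big(\ddot w+(1-M^2)w\big)=k^{-1/2}Pv+\tfrac12(k^{-3/2}k')'v .$$
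By (2.1), (3.1) and (3.2),
$$\|g\|\le Cr^{-1-2\gamma}\|w\|+a(r),\qquad a(r)^2=k^{-1}\int_{|x|=r}|F|^2,\qquad R\int_{r_0}^{4R}a^2\,dr\lesssim Q^2.\tag{3.5}$$
Define $\mathcal E(r)=\|\dot w\|^2+\|w\|^2-\|Mw\|^2$. Then
$$\mathcal E'=2\frac{(rk)'}{rk}\|Mw\|^2+2\operatorname{Re}\langle g,\dot w\rangle .$$
Let $\varpi=2-r^{-\gamma}+\epsilon r/R$ with $0<\epsilon<1$. For $r_0<r\le3R$ we have $\varpi\asymp1$ and
$$(\varpi\mathcal E)'\ge\varpi'\big(\|\dot w\|^2+\|w\|^2\big)+\Big(\frac cr-\varpi'\Big)\|Mw\|^2-C\big(r^{-1-2\gamma}\|w\|+a\big)\|\dot w\| .$$
Here $\varpi'=\gamma r^{-1-\gamma}+\epsilon/R$. Fixing $\epsilon$ small and $r_1$ large, we obtain
$$(\varpi\mathcal E)'\ge\frac c{2r}\|Mw\|^2-CR\,a^2\qquad(r_1\le r\le3R).\tag{3.6}$$

Put $Y^2=\langle E\rangle^{1/2}\|\phi\|^2_{L^2(B_{3r_1})}$. We have
$$|\mathcal E(r)|\lesssim\int_{|x|=r}\big(k|\phi|^2+k^{-1}|\nabla\phi|^2\big).$$
So (S3) gives a point of $[2R,3R]$ where $|\mathcal E|\lesssim Q^2$, and a point of $[r_1,2r_1]$ where $|\mathcal E|\lesssim Q^2+Y^2$. Integrating (3.6) gives
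$$\mathcal E(r)\le CQ^2\quad(r_1\le r\le2R),\qquad\int_{2r_1}^{2R}\|Mw\|^2\frac{dr}r\lesssim Q^2+Y^2.\tag{3.7}$$
Now integrate $\|w\|^2\le\mathcal E+\|Mw\|^2$ over dyadic intervals and sum a geometric series. This gives
$$\|\phi\|^2_{L^2(B_r)}\lesssim\tau(r,E)(Q^2+Y^2)\qquad(1\le r\le4R).\tag{3.8}$$
It remains to prove $Y\lesssim Q$.

Suppose this fails. Then there is a sequence of triples $(R,E,\phi)$ with
$$\|\phi\|_{L^2(B_{3r_1})}=1,\qquad Q^2=o(\kappa),\qquad\kappa:=\langle E\rangle^{1/2}.$$
Since $Q^2\gtrsim\kappa R^{-1-\mu/2}$, we have $R\to\infty$. By (3.8), the definition of $Q$, and (S3), in $L^2$ of every fixed ball we have
$$\phi=O(1),\qquad\nabla\phi=O(\kappa),\qquad F=o(\kappa).\tag{3.9}$$
Passing to a subsequence, $E$ either converges or tends to $+\infty$.

**Step 2: the energies converge.** The limit energy is nonnegative, because $R\to\infty$. A subsequence of the $\phi$ converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. By elliptic regularity it also converges strongly in $H^1_{\rm loc}(|x|>r_0)$.

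We keep the notation $E,\phi,w,\mathcal E$ for the limits. Then $\phi\ne0$ and $(-\Delta+V-E)\phi=0$. By (3.7),
$$\mathcal E\le0\ \text{ on }(r_1,\infty),\qquad\int_{2r_1}^\infty\|w\|^2\frac{dr}r\le\int_{2r_1}^\infty\|Mw\|^2\frac{dr}r<\infty.\tag{3.10}$$

Let $n=rk$, so that $\dot n\asymp1$ and $n\to\infty$. We work where $r>r_1$ and $n\ge1$. For $m\ge1$ put $s=mn^{-3/4}$, choose $\Gamma$ with $\dot\Gamma=s$, and set $y=e^\Gamma w$. Then
$$\ddot y=2s\dot y-(s^2-\dot s+1-M^2)y+e^\Gamma g/k,\qquad\|e^\Gamma g/k\|\lesssim\|y\|/n .$$
Consider
$$\mathcal G=n^2\|\dot y\|^2+(n^2-n+n^2s^2)\|y\|^2-\|\nu y\|^2 .$$
Differentiation gives
$$\begin{aligned}\dot{\mathcal G}&=(2n\dot n+4n^2s)\|\dot y\|^2+\dot n\big(2n-1+\tfrac12m^2n^{-1/2}\big)\|y\|^2+2\operatorname{Re}\big\langle(n^2\dot s-n)y+n^2e^\Gamma g/k,\,\dot y\big\rangle\\&\ge4mn^{5/4}\|\dot y\|^2+c(n+m^2n^{-1/2})\|y\|^2-C(n+mn^{1/4})\|y\|\|\dot y\| .\end{aligned}$$
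This is nonnegative for all $n\ge1$ once $m$ is large. On the other hand,
$$e^{-2\Gamma}n^{-2}\mathcal G=\mathcal E+2s\operatorname{Re}\langle\dot w,w\rangle+(2s^2-n^{-1})\|w\|^2.\tag{3.11}$$

Suppose $w(r_2)\ne0$ at some point $r_2$ of this region. For large $m$, (3.11) gives $\mathcal G(r_2)>0$, and hence $\mathcal G>0$ on $[r_2,\infty)$. For large $r$ we have $2s^2<n^{-1}$ and $\mathcal E\le0$. So (3.11) forces $\|w\|^2$ to be eventually strictly increasing, which contradicts (3.10).

Thus $\phi$ has compact support. By (S4), $\phi=0$, a contradiction.

**Step 3: $E\to+\infty$.** Let $z=E+i\kappa$. Write the resolvents as Laplace transforms of the unitary groups. Then (S1) gives
$$\|(H-z)^{-1}-(-\Delta-z)^{-1}\|_{L^2\to L^2}=o(\kappa^{-1}).$$
Put $\zeta=\chi(|x|/(5r_1))$ and $\tilde\phi=(-\Delta-z)^{-1}(H-z)(\zeta\phi)\in H^2$. By (3.9), $\|(H-z)(\zeta\phi)\|_2=O(\kappa)$. Hence $\|\tilde\phi-\zeta\phi\|_2=o(1)$. In $L^2(B_{5r_1})$ we have
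$$\tilde F:=(-\Delta-E)\tilde\phi=F+i\kappa(\tilde\phi-\phi)=o(\kappa).$$
By (S3), $\nabla\tilde\phi=O(\kappa)$ in $L^2(B_{4r_1})$. Since $V$ is bounded for $|x|\geq r_0$, (S3) also gives $\nabla(\tilde\phi-\phi)=o(\kappa)$ in $L^2(3r_1<|x|<4r_1)$.

With $\nabla_T$ the tangential gradient, Rellich's identity reads
$$\begin{aligned}\int_{B_r}\big(|\nabla\tilde\phi|^2+E|\tilde\phi|^2\big)={}&r\int_{|x|=r}\big(|\partial_r\tilde\phi|^2+E|\tilde\phi|^2-|\nabla_T\tilde\phi|^2\big)\\&+(d-1)\operatorname{Re}\int_{|x|=r}\overline{\tilde\phi}\,\partial_r\tilde\phi+\operatorname{Re}\int_{B_r}\tilde F\,\overline{(2x\cdot\nabla+d-1)\tilde\phi}.\end{aligned}$$
Average this over $r\in[3r_1,4r_1]$. The left side is at least $(1-o(1))E$. The last two terms are $o(E)$.

In the first term on the right, we may replace $\tilde\phi$ by $\phi$ at a cost $o(E)$. By (3.9), the result is the average of $rk\,\mathcal E(r)$ up to $O(\kappa)$. By (3.7), that average is at most $C\kappa Q^2=o(E)$. This contradiction completes the proof. ∎

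## 4. Almost orthogonality of WKB waves

### 4.1 A lemma on the sphere

Let $\Pi_\ell(\omega,\omega')$ be the kernel of the projection onto harmonics of degree $\ell$. The following is a short-time semiclassical dispersive estimate.

**Lemma 4.1.** *Let $\varphi$ and $B$ range over bounded subsets of $C^\infty([0,z_0])$, with $\varphi$ real and $|\varphi'|\ge c>0$. For each sufficiently small fixed $\delta>0$, uniformly for $L\gtrsim1$,*
$$\Big|\sum_{\ell\geq0}e^{iL\varphi(\nu^2/L^2)}B(\nu^2/L^2)\,\chi\Big(\frac\nu{\delta L}\Big)\Pi_\ell(\omega,\omega')\Big|\lesssim L^{(d-1)/2},\qquad\nu=\ell+\nu_0 .$$

*Proof.* Let $\Psi(\nu)=L\varphi(\nu^2/L^2)$. If $\delta$ is small, then on $0<\nu\le2\delta L$,
$$|\Psi'|\asymp\nu/L,\qquad|\Psi'|\le1,\qquad|\Psi''|\asymp L^{-1},\qquad|\Psi^{(m)}|\lesssim L^{1-m}.$$

Suppose the angle $\theta$ between $\omega$ and $\omega'$ is at most $\pi/2$. For $\nu\geq 1+\nu_0$ we have
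$$\Pi_\ell=\sum_\pm e^{\pm i\nu\theta}a_\pm(\nu,\theta),\qquad|\partial_\nu^ma_\pm|\lesssim\nu^{d-2-m}\langle\nu\theta\rangle^{-\nu_0},\tag{4.1}$$
where $a_\pm$ are defined for real $\nu$. For $d=2$ this is clear. For $d\ge3$, the Mehler–Dirichlet formula [DLMF, 18.10.1] expresses $\Pi_\ell$ as a polynomial of degree $d-2$ in $\nu$, multiplied by
$$(\sin\theta)^{1-2\nu_0}\int_{-\theta}^\theta e^{i\nu s}(\cos s-\cos\theta)^{\nu_0-1}ds=\int_{-1}^1e^{i\nu\theta y}(1-y^2)^{\nu_0-1}G(y,\theta)\,dy .$$
Here $G$ is smooth on $[-1,1]\times[0,\pi/2]$. Separating the two endpoints by a partition of unity gives (4.1). For the angle $\pi-\theta$, there is an additional factor $(-1)^\ell=e^{i\pi(\nu-\nu_0)}$.

Since $|\Pi_\ell|\lesssim\langle\nu\rangle^{d-2}$, the terms with $\nu\lesssim L^{1/2}$ contribute $O(L^{(d-1)/2})$. Split the rest smoothly into dyadic pieces $\nu\asymp\Lambda$, with $L^{1/2}\lesssim\Lambda\lesssim L$. By Poisson summation, each piece is bounded by
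$$\sum_\pm\sum_{n\in\mathbb Z}\Big|\int e^{i(\Psi(\nu)\pm\nu\theta+\pi n\nu)}a_{\pm,\Lambda}(\nu)\,d\nu\Big|,\qquad|a_{\pm,\Lambda}^{(m)}|\lesssim\Lambda^{d-2-m}\langle\Lambda\theta\rangle^{-\nu_0}.$$
There are three cases.

* If $n\ne0$, the phase has derivative at least $|n|/2$ in modulus. The integral is $O(\Lambda^{d-1}(\Lambda|n|)^{-m})$ for every $m$, and these terms sum to $O(1)$.
* If $n=0$ and $\theta$ is not comparable to $\Lambda/L$, the derivative has modulus $\gtrsim\Lambda/L$. The integral is $O(\Lambda^{d-1}(\Lambda^2/L)^{-m})$, and these terms sum to $O(L^{(d-1)/2})$.
* There remain $n=0$ and the $O(1)$ values of $\Lambda$ with $\theta\asymp\Lambda/L$. Van der Corput's lemma gives the bound $L^{1/2}\Lambda^{d-2}(\Lambda^2/L)^{-\nu_0}=L^{(d-1)/2}$. ∎

### 4.2 Cells and WKB operators

For dyadic $\rho\ge2$ put $\lambda_\rho=c_0\rho^{-\mu}/4$. A *cell* is a pair $\alpha=(\rho,\lambda)$ with $\lambda\in\{\lambda_\rho,2\lambda_\rho,4\lambda_\rho,\dots\}$. It is a *bottom cell* if $\lambda=\lambda_\rho$. To each cell we attach
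$$\kappa=\lambda^{1/2},\qquad T=\rho/\kappa,\qquad N=\rho\kappa\gtrsim1,$$
and the smooth energy cutoff
$$b_\alpha(E)=\begin{cases}\chi(E/\lambda),&\lambda=\lambda_\rho,\\1_{E>0}\big(\chi(E/\lambda)-\chi(2E/\lambda)\big),&\lambda>\lambda_\rho.\end{cases}$$
For fixed $\rho$, these cutoffs sum to $1$ on $[-\lambda_\rho,\infty)$. On $\operatorname{supp}b_\alpha$ we have $k\asymp\kappa$ for $\rho/2\le r\le4\rho$.

Define
$$\xi(r,E,\nu)=\big(E+U(r)-\nu^2/r^2\big)_+^{1/2},\qquad\psi_\pm=\xi^{-1/2}\exp\Big(\pm i\int_1^r\xi(s,E,\nu)\,ds\Big).$$
We use $\psi_\pm$ only where (3.1) holds and $\nu\le rk/2$. There,
$$\xi\asymp k,\qquad P\psi_\pm=\mathsf q\,\psi_\pm,\qquad\mathsf q=\xi^{1/2}(\xi^{-1/2})''=O(r^{-2}),\qquad\psi_+'\psi_--\psi_+\psi_-'=2i .\tag{4.2}$$
For small $\delta$, the condition $\nu\le2\delta N$ implies $\nu\le rk/2$ when $E\in\operatorname{supp}b_\alpha$ and $\rho/2\le r\le4\rho$. For $g\in\mathcal H$ set
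$$\mathcal T_\alpha^\pm g=1_{A_\rho}\,\mathcal F\Big(b_\alpha(E)\,\chi\Big(\frac{\nu}{\delta N}\Big)\psi_\pm\,g\Big).$$

**Proposition 4.2.** *If $\delta>0$ is fixed and sufficiently small, then*
$$\sum_\alpha\|\mathcal T^\pm_\alpha g\|_X^2\lesssim\|g\|_{\mathcal H}^2.$$

*Proof.* The two signs are related by complex conjugation and time reversal. We treat $\mathcal T_\alpha=\mathcal T_\alpha^+$. Plancherel's theorem, Lemma 2.2 and (4.2) give
$$\|\mathcal T_\alpha\|_{\mathcal H\to L^2L^2}\lesssim T^{1/2},\qquad\|\mathcal T_\alpha\|_{\mathcal H\to X}\lesssim1.\tag{4.3}$$

Let $\alpha'=(\rho',\lambda')$ be a second cell, with parameters $\kappa',T',N'$. We will prove that, for some $\epsilon_0>0$,
$$\|\mathcal T_\alpha\mathcal T_{\alpha'}^*\|_{X'\to X}\lesssim(\rho'/\rho)^{\epsilon_0}\qquad(\rho'\le\rho).\tag{4.4}$$
This product vanishes unless the supports of $b_\alpha$ and $b_{\alpha'}$ meet. For given $\alpha$ and any $\rho'$, that happens for $O(1+|\log(\rho/\rho')|)$ values of $\lambda'$. So (4.4) and Schur's test give
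$$\Big\|\sum_\alpha\mathcal T_\alpha^*F_\alpha\Big\|_{\mathcal H}^2\lesssim\sum_\alpha\|F_\alpha\|^2_{X'},$$
which is dual to the proposition.

By (4.3), we may assume $\rho\ge C_0\rho'$ for a large constant $C_0$. We also assume that the supports meet.

**Step 1: the phase.** Put $K(s)=(\lambda+s^{-\mu})^{1/2}$. If $\alpha'$ is a bottom cell, then $\lambda\lesssim\lambda'\asymp\rho'^{-\mu}$. Otherwise, $\lambda\asymp\lambda'\gtrsim\rho'^{-\mu}$. In both cases $K(\rho')\asymp\kappa'$ and $K(\rho)\asymp\kappa$. Since $s^{\mu/2}K(s)$ increases,
$$sK(s)\gtrsim(s/\rho')^{1-\mu/2}N'\qquad(s\ge\rho').\tag{4.5}$$
In particular,
$$N'/N\lesssim(\rho'/\rho)^{1-\mu/2},\qquad T'/T\lesssim\rho'/\rho.\tag{4.6}$$

Write $E=\lambda y$ and $\nu^2=N'^2z$. If $\alpha$ is a bottom cell, let $I=[-2,2]$ and $I^*=[-4,4]$. Otherwise let $I=[1/2,2]$ and $I^*=[1/4,4]$. By (3.1) and (4.5), there is $z_0>0$ such that
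$$\xi(s)^2=\lambda y+U(s)-N'^2z/s^2\asymp K(s)^2\qquad(y\in I^*,\ 0\le z\le z_0,\ \rho'\le s\le2\rho).$$

Fix $r\in[\rho,2\rho]$ and $r'\in[\rho',2\rho']$, and let $\Phi(y,z)=\int_{r'}^r\xi\,ds$. Since $\xi^2$ is affine in $(y,z)$,
$$\partial_y^j\partial_z^m\Phi=C_{j,m}\int_{r'}^r\lambda^j\,(N'/s)^{2m}\,\xi^{1-2j-2m}\,ds,\qquad C_{j,m}\ne0 .$$
For $m=0$ and $j\ge1$, the integrand is $\lesssim\kappa$. It is comparable to $\kappa$ when $s\asymp\rho$.

For $m\ge1$, (4.5) bounds the integrand by a constant times
$$\frac{N'^2}{s^2K(s)}\lesssim\frac{N'}{s}\,(s/\rho')^{-(1-\mu/2)}.$$
For $(j,m)=(0,1)$, this bound is attained up to a constant when $s\asymp\rho'$. Therefore
$$|\partial_y^j\Phi|\lesssim N\ \ (j\ge1),\qquad|\partial_y^2\Phi|\asymp N,\qquad|\partial_y^j\partial_z^m\Phi|\lesssim N'\ \ (m\ge1),\qquad|\partial_z\Phi|\asymp N'.\tag{4.7}$$
Neither $z_0$ nor these constants depend on $\delta$ or on $C_0\geq8$.

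**Step 2: the kernel.** For $C_0$ large we have $N\geq2N'$, so $\chi(\nu/(\delta N))=1$ on the support of $\chi(\nu/(\delta N'))$. Thus $\mathcal T_\alpha\mathcal T_{\alpha'}^*$ is a convolution in time, with kernel
$$\mathcal K(t,r\omega,r'\omega')=\frac{\lambda\,(\kappa\kappa')^{-1/2}}{2\pi(rr')^{(d-1)/2}}\sum_\ell\chi\Big(\frac\nu{\delta N'}\Big)\,\mathcal I\Big(\frac{\nu^2}{N'^2}\Big)\,\Pi_\ell(\omega,\omega'),\tag{4.8}$$
where
$$\mathcal I(z)=\int e^{i(\Phi(y,z)-Nyt/T)}A(y,z)\,dy,\qquad A=b_\alpha(\lambda y)\,b_{\alpha'}(\lambda y)\Big(\frac{\kappa\kappa'}{\xi(r)\xi(r')}\Big)^{1/2}.$$
The amplitude $A$ is supported in $y\in I$. It is uniformly bounded in $C^\infty$, because $\lambda\lesssim\lambda'$ and $N'\lesssim N$.

Let $h=N^{-1}\partial_y\Phi$. By (4.7), $h$ is bounded in $C^\infty$, $|\partial_yh|\asymp1$, and $|\partial_zh|\lesssim N'/N$. The last quantity is small when $C_0$ is large. Fix an interval $I_1$ such that each of $I\subset I_1\subset I^*$ lies in the interior of the next.

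Suppose first that $t/T\notin h(I_1,0)$. Then $|h-t/T|\gtrsim\langle t/T\rangle$ on $I\times[0,z_0]$. Integration by parts gives $|\mathcal I|\lesssim(N\langle t/T\rangle)^{-m}$ for every $m$. The sum over $\ell$ costs at most $N'^{d-1}\lesssim N^{d-1}$.

Suppose next that $t/T\in h(I_1,0)$. Then $|t|\lesssim T$. For each $z$, the equation $h(y,z)=t/T$ has a unique solution $y(z)$, which stays away from $\partial I^*$ and is bounded in $C^\infty$. Stationary phase with parameters [So, §1.1] gives
$$\mathcal I(z)=N^{-1/2}e^{i\Theta(z)}B(z),\qquad\Theta(z)=\Phi(y(z),z)-Ny(z)t/T,$$
with $B$ bounded in $C^\infty$. Since $\Theta'(z)=(\partial_z\Phi)(y(z),z)$, estimate (4.7) shows that $\varphi=(\Theta-\Theta(0))/N'$ satisfies the hypotheses of Lemma 4.1. We fix $\delta$ accordingly and apply that lemma with $L=N'$.

In both cases, the sum in (4.8) is $O(N^{-1/2}N'^{(d-1)/2}\langle t/T\rangle^{-2})$. Hence
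$$|\mathcal K|\lesssim T^{-1}\Big(\frac{\kappa'}\rho\Big)^{\frac{d-2}2}\langle t/T\rangle^{-2}=T^{-1}\Big(\frac{N'}{N\,TT'}\Big)^{\frac{d-2}4}\langle t/T\rangle^{-2}.\tag{4.9}$$

**Step 3: interpolation.** For $2\le p_1\le\infty$, (4.9) and Young's inequality give
$$\|\mathcal T_\alpha\mathcal T_{\alpha'}^*\|_{L^{p_1'}L^1\to L^{p_1}L^\infty}\lesssim T^{\frac2{p_1}-1}\Big(\frac{N'}{N\,TT'}\Big)^{\frac{d-2}4}.$$
By (4.3), the norm on $L^2L^2$ is $O((TT')^{1/2})$.

Put $\theta=1-2/q=4/(dp)$. Since $2\le p\le q$, there is $p_1\in[2,\infty]$ with $1/p=(1-\theta)/2+\theta/p_1$. Note that
$$\frac{1-\theta}2-\frac{\theta(d-2)}4=\frac12-\frac1p,\qquad\theta\Big(\frac2{p_1}-1\Big)=\frac2p-1 .$$
The Riesz–Thorin theorem for mixed norms therefore gives
$$\|\mathcal T_\alpha\mathcal T_{\alpha'}^*\|_{X'\to X}\lesssim\Big(\frac{T'}T\Big)^{\frac12-\frac1p}\Big(\frac{N'}N\Big)^{\frac{\theta(d-2)}4}.$$
Both exponents are nonnegative. At least one is positive, because $p>2$ when $d=2$. Now (4.6) proves (4.4). ∎

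## 5. Proofs of Theorems 1 and 2

Fix a dyadic number $R_1\ge4r_1$.

**Proposition 5.1.** *Let $R\ge R_1$ be dyadic. Let $u\in L^2(\mathbb R;D(H))$, with $\hat u$ supported in a compact subset of $[-\lambda_R,\infty)$. Then, uniformly in $R$ and $u$,*
$$\|u\|_{X(B_R)}^2\lesssim\mathcal Q^2:=\int Q_{R,E}(\hat u(E))^2\,dE .$$

*Proof.* Write $u_\alpha=b_\alpha(i\partial_t)u$. We use the Littlewood–Paley inequality in time for $L^q$-valued functions [BCP]. Since $2\le p,q<\infty$, it gives, together with Minkowski's inequality,
$$\|u\|^2_{X(B_R)}\lesssim\sum_\lambda\|u_{(R_1,\lambda)}\|^2_{X(B_{R_1})}+\sum_{\alpha:\ R_1\le\rho\le R/2}\|u_\alpha\|^2_{X(A_\rho)}.\tag{5.1}$$
The constant is uniform, by dilation invariance in time.

**The inner ball.** Apply Lemma 2.1 with $\tilde H=H$ and $T=\lambda^{-1/2}\lesssim1$ to $\chi(|x|/R_1)u_{(R_1,\lambda)}$. By (S1) and (S3), the first sum in (5.1) is bounded by a constant times
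$$\int\Big(\langle E\rangle^{1/2}\|\hat u\|^2_{L^2(B_{3R_1})}+\langle E\rangle^{-1/2}\|(H-E)\hat u\|^2_{L^2(B_{3R_1})}\Big)dE .$$
This is $O(\mathcal Q^2)$, by (3.3) and the bound $\tau(R,E)\gtrsim\langle E\rangle^{-1/2}$.

**The source term.** Let $\zeta$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put
$$v=\zeta(r/R)\,r^{(d-1)/2}\hat u,\qquad G=Pv.$$
For dyadic $\rho\in[R_1/2,2R]$ we claim
$$\int_\rho^{2\rho}r\Big(\|k^{-1/2}G\|_{\mathcal H}^2+\|k^{-1/2}r^{-2}v\|^2_{\mathcal H}\Big)dr\lesssim\Big(\rho^{-4\gamma}+\frac\rho R\Big)\mathcal Q^2.\tag{5.2}$$
To see this, use (2.1). The terms containing $W$ or $r^{-2}$ contribute $O(\rho^{-4\gamma}\mathcal Q^2)$, by (3.2) and (3.3). The term $(H-E)\hat u$ contributes $O((\rho/R)\mathcal Q^2)$, because $\tau(\rho,E)\lesssim(\rho/R)\tau(R,E)$. The commutator with $\zeta(r/R)$ occurs only for $\rho\asymp R$, and contributes $O(\mathcal Q^2)$ by (S3).

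For each cell in the second sum of (5.1), split
$$b_\alpha v=v_\alpha^{\rm ang}+v_\alpha^{\rm rad},\qquad v_\alpha^{\rm rad}=b_\alpha\,\chi\Big(\frac{\nu}{\delta N}\Big)v .$$

**Large angular momentum.** These cutoffs commute with $P$. On the support of $v_\alpha^{\rm ang}$ we have $M\gtrsim1$ for $r\in[\rho/2,4\rho]$. Lemma 2.2 and bounded overlap give
$$\sum_\alpha\|\mathcal Fv_\alpha^{\rm ang}\|^2_{X(A_\rho)}\lesssim\int_{R_1/2}^{2R}\Big(r^{-1}\|Mk^{1/2}v\|^2_{\mathcal H}+r\|k^{-1/2}G\|^2_{\mathcal H}\Big)dr\lesssim\mathcal Q^2,$$
by (3.4) and (5.2).

**Small angular momentum.** Fix $E\ge-\lambda_R$ and a spherical harmonic. Since $rk$ is increasing, the inequality $\nu\le rk/2$ at a point $r$ persists on $[r,3R]$. On that interval set
$$a_\pm=\pm(2i)^{-1}(v'\psi_\mp-v\psi_\mp').$$
By (4.2),
$$v=a_+\psi_++a_-\psi_-,\qquad a_\pm'=\pm(2i)^{-1}\psi_\mp(G-\mathsf qv),\qquad a_\pm(3R)=0.$$
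Define $h_\pm(s)\in\mathcal H$ to be zero for $E<-\lambda_R$, and otherwise
$$h_\pm(s)=\mp(2i)^{-1}\,1_{\{\nu\le sk(s,E)/2\}}\,\psi_\mp(s)\,(G-\mathsf qv)(s).$$
Then $a_\pm(r)=\int_r^{3R}h_\pm(s)\,ds$, and so
$$1_{A_\rho}\mathcal Fv_\alpha^{\rm rad}=\sum_\pm\int_{R_1}^{3R}1_{\{|x|<s\}}\,\mathcal T_\alpha^\pm h_\pm(s)\,ds .$$
The functions $h_\pm$ do not depend on $\alpha$, and multiplication by $1_{\{|x|<s\}}$ is a contraction on $X$. By Minkowski's inequality, Proposition 4.2, and (5.2) with Cauchy–Schwarz,
$$\Big(\sum_\alpha\|\mathcal Fv_\alpha^{\rm rad}\|^2_{X(A_\rho)}\Big)^{1/2}\lesssim\sum_\pm\int_{R_1}^{3R}\|h_\pm(s)\|_{\mathcal H}\,ds\lesssim\sum_{\substack{\rho\text{ dyadic}\\R_1\le\rho\le2R}}\Big(\rho^{-2\gamma}+\Big(\frac\rho R\Big)^{1/2}\Big)\mathcal Q\lesssim\mathcal Q .$$
This proves the proposition. ∎

**Proof of Theorem 2.** Choose $\vartheta\in\mathcal S(\mathbb R)$ with $\operatorname{supp}\hat\vartheta\subset[0,1]$ and $|\vartheta|\ge1$ on $[0,1]$. For $f$ with compact spectral support, put $u=\vartheta(t/T)e^{-itH}f$. The support of $\hat u$ lies in the spectral support of $f$ plus $[0,1/T]$. Plancherel's theorem gives
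$$\int\big(T^{-1}\|\hat u\|_2^2+T\|(H-E)\hat u\|_2^2\big)\,dE\lesssim\|f\|_2^2.\tag{5.3}$$

*Nonnegative energies.* Suppose $f=P_cf$. Let $R\ge R_1$ be dyadic and let $T\ge R^{1+\mu/2}$. For $E\ge0$ we have $\tau(R,E)\le T$, so there is $R'\ge R$ with $\tau(R',E)=T$. Applying (3.3) at radius $R'$, with $r=4R$, gives
$$Q_{R,E}(\hat u)^2\lesssim Q_{R',E}(\hat u)^2\le T^{-1}\|\hat u\|_2^2+T\|(H-E)\hat u\|_2^2 .$$
By Proposition 5.1 and (5.3),
$$\|e^{-itH}f\|_{L^p([0,T];L^q(B_R))}\lesssim\|f\|_2 .$$
Translate the time interval to $[-T/2,T/2]$. Let $T\to\infty$ and then $R\to\infty$. By density, this proves (1.1).

*Negative energies.* Suppose $f$ has spectral support in $[-\lambda_R,0]$, with $R\ge R_1$ dyadic. Take $T=R^{1+\mu/2}$. On the support of $\hat u$ we have $|E|\le R^{-\mu}$, and hence $\tau(R,E)\asymp T$. Proposition 5.1 and (5.3) give $\|u\|_{X(B_R)}\lesssim\|f\|_2$.

For the exterior, let $\zeta=1-\chi(2|x|/R)$. Then
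$$(i\partial_t-H_R)(\zeta u)=\zeta(i\partial_t-H)u+\zeta Wu+[\Delta,\zeta]u .$$
Here $|\zeta W|\lesssim T^{-1}$. Use (S3), with $\kappa=R^{-\mu/2}$, for the commutator. By (5.3), the right side has $L^2L^2$ norm $O(T^{-1/2}\|f\|_2)$. So (S2) and Lemma 2.1 give $\|\zeta u\|_X\lesssim\|f\|_2$.

Thus $e^{-itH}1_{[-\lambda_R,0]}(H)$ satisfies a uniform Strichartz estimate on intervals of length $R^{1+\mu/2}$. If $0<\varepsilon\le\lambda_{R_1}$, choose $R$ with $\lambda_{2R}<\varepsilon\le\lambda_R$. This length is then comparable to $\varepsilon^{-1/2-1/\mu}$. Covering $J$ by such intervals and adding (1.1) gives (1.3). If $\varepsilon>\lambda_{R_1}$, then (1.3) follows directly from (S1). ∎

**Proof of Theorem 1.** Estimate (1.1) was proved above. Composing it with its dual gives (1.2) with the integral taken over a fixed half-line. Since $(p,\tilde p)\ne(2,2)$, we have $\tilde p'<p$. The Christ–Kiselev lemma [CK] then gives the retarded estimate (1.2). ∎

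## 6. Proof of Theorem 3

### 6.1 Failure at the double endpoint

The obstruction is that the spectral density does not vanish at $E=0^+$, a phenomenon found in [Yaf, FS]. We prove the version we need. Let $m_g$ be the spectral measure of $g$ for $H$, and put
$$s=\tfrac12+\tfrac\mu4+\gamma,\qquad\|g\|_*=\|\langle x\rangle^sg\|_2.$$

**An upper bound.** In every dimension $d\geq2$,
$$m_g([E-\eta,E+\eta])\lesssim\eta\|g\|_*^2\qquad(E\ge0,\ \eta>0).\tag{6.1}$$
This is trivial for $\eta\ge1$. For $\eta<1$, choose $R\ge1$ with $\tau(R,E)=1/\eta$. If $\phi$ has spectral support in $[E-\eta,E+\eta]$, then $Q_{R,E}(\phi)^2\le2\eta\|\phi\|_2^2$. Hence
$$\|\phi\|^2_{L^2(B_r)}\lesssim\eta\, r^{1+\mu/2}\|\phi\|_2^2\qquad(r\geq1),$$
by (3.3) for $r\le R$, and trivially for $r\ge R$. Summing dyadically gives $\|\langle x\rangle^{-s}\phi\|_2^2\lesssim\eta\|\phi\|_2^2$. Duality gives (6.1).

For $z=E+i\eta$ with $E\geq0$ and $\eta>0$, define the seminorm
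$$\mathcal N_z(g)=\eta^{1/2}\|(H-z)^{-1}g\|_2=\Big(\int\frac{\eta\,dm_g(E')}{(E'-E)^2+\eta^2}\Big)^{1/2}.$$
By (6.1), $\mathcal N_z(g)\lesssim\|g\|_*$. Moreover, the region $|E'-E|>A\eta$ contributes $O(A^{-1}\|g\|_*^2)$ to the integral.

**A lower bound.** For $z$ in the closed first quadrant with $|z|\le1$, let $k=(z+U)^{1/2}$ be the principal root. Set
$$\phi_z=(1-\chi(r/r_0))\,r^{-(d-1)/2}k^{-1/2}\exp\Big(i\int_{2r_0}^rk\Big),\qquad g_z=(-\Delta+V-z)\phi_z .$$
We have $|k|\gtrsim r^{-\mu/2}$ and $k^{1/2}(k^{-1/2})''=O(r^{-2})$. Thus $g_z$ is supported in $r\geq r_0$ and
$$|g_z|\lesssim r^{-(d-1)/2}\,r^{-1-\mu/4-2\gamma}.$$
By dominated convergence, $\|g_z-g_0\|_*\to0$ as $z\to0$.

For $\eta>0$, the function $\phi_z$ decays exponentially and lies in $D(H)$. Since $\eta=2\operatorname{Re}k\operatorname{Im}k\ge\sqrt2\,|k|\operatorname{Im}k$,
$$\mathcal N_z(g_z)^2=\eta\|\phi_z\|_2^2\gtrsim\int_{2r_0}^\infty2\operatorname{Im}k\;\exp\Big(-2\int_{2r_0}^r\operatorname{Im}k\Big)dr=1 .$$
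Choose $g\in C_c^\infty$ with $\|g-g_0\|_*$ sufficiently small. Then $\mathcal N_z(g)\gtrsim1$ for all small $z$. Fix $A$ large and take $\eta=E/(2A)$. We obtain $m_g([E/2,3E/2])\gtrsim E$ for all small $E>0$. Therefore
$$\int_{(0,\infty)}E^{-1}\,dm_g(E)=\infty.\tag{6.2}$$

**Conclusion.** Suppose (1.2) holds with $p=\tilde p=2$. Apply it to $F(t)=1_{t>0}e^{-\eta t}g$ and pair the result with $F$. After cancelling a factor $1/(2\eta)$, we get
$$\Big|\int_{[0,\infty)}\frac{dm_g(E)}{\eta+iE}\Big|\le C\|g\|^2_{2d/(d+2)}\qquad\text{for all }\eta>0.$$
Taking imaginary parts and letting $\eta\to0$ contradicts (6.2). This proves (a).

### 6.2 Optimality of the decay exponent

We use quasimodes in a waveguide, in the spirit of [GVV]. We may assume $\max(1,\mu)<\beta<1+\mu/2$. Write $x=(x_1,x')$.

Choose a real $W_0\in C_c^\infty(\mathbb R^{d-1})$ such that $-\Delta+W_0$ has an eigenvalue $-e_0<0$, with normalized eigenfunction $h\in\mathcal S(\mathbb R^{d-1})$. Let $\zeta\in C_c^\infty((1/2,4))$ be real and equal to $1$ on $[3/4,3]$. Put
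$$W(x)=\sum_{R\in\{8,8^2,\dots\}}R^{-\beta}\zeta(x_1/R)\,W_0(x'/R^{\beta/2}).$$
The summands have disjoint supports, and $W=O(\langle x\rangle^{-\beta})$. Since $\beta>1$, the Kato–Agmon–Simon theorem [ReS, Theorem XIII.58] shows that $H$ has no positive eigenvalues. So the range of $1_{(0,\infty)}(H)$ lies in the continuous subspace.

For large $R$ in the sum, set $T=R^{1+\mu/2}$, $a=T^{1/2}$ and $b=R^{\beta/2}$. Then
$$R^{\mu/2}\ll b\ll a\ll R.$$
Let $(y(t),\xi(t))$ solve $y'=2\xi$ and $\xi'=U'(y)$, with $y(0)=R$, $\xi>0$ and energy $\xi^2-U(y)=E_0:=R^{-\mu}$. For a small fixed $\epsilon>0$, we have $y\in[R,2R]$ on $[0,\epsilon T]$.

Take a normalized $g\in C_c^\infty(\mathbb R)$, and let $S'=\xi^2+U(y)+e_0b^{-2}$. Define the $L^2$-normalized function
$$\Psi(t,x)=e^{i\xi(x_1-y)+iS}\,(ab^{d-1})^{-1/2}\,g\Big(\frac{x_1-y}a\Big)h\Big(\frac{x'}b\Big).$$
Then $(i\partial_t-H)\Psi$ is the sum of two terms. One contains $a^{-2}g''$, and the other is
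$$\big(U(|x|)-U(y)-U'(y)(x_1-y)\big)\Psi .$$
By Taylor's theorem, the bracket is $O(R^{-\mu-2}|x-(y,0)|^2)$ on the support of $\Psi$. Hence $\|(i\partial_t-H)\Psi\|_2\lesssim T^{-1}$ on $[0,\epsilon T]$. Similarly,
$$\|(H-E_0)\Psi(0)\|_2\lesssim R^{-\mu/2}a^{-1}+b^{-2}+R^{-\mu-1}a=o(E_0).$$
So $f=1_{(0,\infty)}(H)\Psi(0)$ satisfies $\|f-\Psi(0)\|_2=o(1)$ and $\|f\|_2\le1$.

For $\epsilon$ small and $R$ large, Duhamel's formula gives $|\langle e^{-itH}f,\Psi(t)\rangle|\ge1/2$ on $[0,\epsilon T]$. Since $\|\Psi(t)\|_{q'}\asymp(ab^{d-1})^{1/2-1/q}$, we conclude that
$$\|e^{-itH}f\|_{L^p(\mathbb R;L^q)}\gtrsim T^{1/p}(ab^{d-1})^{-(1/2-1/q)}=(a/b)^{(d-1)(1/2-1/q)}.$$
For $q>2$, the right side tends to infinity with $R$. This proves (b). ∎
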